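\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\A}{\mathbf A}
\newcommand{\Lm}{\mathcal L}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title{Optimal Decay Rates and a Poisson Ratio Threshold for the Three-Dimensional System of Thermoelasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the classical system of linear thermoelasticity in a smooth, bounded, clamped three-dimensional body. Lebeau and Zuazua showed that its energy never decays uniformly if the body is convex, and proved polynomial decay in two dimensions. We address the question of the optimal rate in three dimensions, for data in the domain of the generator.

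We first show that no strictly convex body admits an energy decay rate better than $t^{-2}$. We then show that a generic body attains the rate $t^{-2}$ if the Poisson ratio is at most $1/3$. This threshold is exact. For every larger Poisson ratio there is an open set of strictly convex bodies in which the optimal rate is generically $t^{-1}$. The slower decay is caused by shear waves that travel around a triangle under total reflection.
\vskip.3cm
\noindent\textbf{Key terms:} Thermoelasticity, optimal decay rate, resolvent estimate, overdetermined eigenvalue problem, total reflection
\end{abstract}

\section{Introduction}

\subsection{Motivation and Literature}

Linear thermoelasticity is one of the oldest models of hyperbolic-parabolic coupling. Its only dissipation is heat conduction, and the temperature reacts only to changes of volume. A shear wave therefore loses energy only through its interaction with the boundary, and the long-time behavior depends on the shape of the body $\Omega$.

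Dafermos \cite{Daf} showed that the energy of every solution tends to zero exactly when the overdetermined problem
\begin{equation}\label{over}
-\Delta v=\beta^2v,\quad \Div v=0\ \text{ in }\Omega,\qquad v|_{\partial\Omega}=0
\end{equation}
has no nonzero solution. Radially symmetric solutions decay exponentially \cite{JMR}. For general data, Lebeau and Zuazua \cite{LZ} proved that the decay is never uniform in a convex domain. They identified the obstructions as normally reflected, almost tangential and critically polarized shear waves; see also Koch \cite{Koch}. Burq and Lebeau \cite{BL} then studied uniform decay in three dimensions by means of the propagation of polarized defect measures.

The closest result on rates is also in \cite{LZ}. It says that in smooth \emph{planar} domains other than discs and annuli, smooth solutions approach a finite-dimensional space of undamped solutions at a polynomial rate. Duyckaerts \cite{Duy} obtained polynomial decay for the related system of magnetoelasticity. These works leave open the actual rate of thermoelastic decay in a three-dimensional body. We know of no published matching upper and lower bounds for a smooth convex body, in two or three dimensions.

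\subsection{PDE Model}

Let $\Omega\subset\mathbb R^3$ be a bounded domain with $C^\infty$ boundary $\Gamma$. The displacement $u$ and the temperature $\theta$ satisfy
\begin{equation}\label{sys}
\left\{\begin{array}{ll}
u_{tt}-\mu\Delta u-(\lambda+\mu)\nabla\Div u+\alpha\nabla\theta=0&\text{in }(0,\infty)\times\Omega,\\
\theta_t-\kappa\Delta\theta+\alpha\Div u_t=0&\text{in }(0,\infty)\times\Omega,\\
u=0,\quad\theta=0&\text{on }(0,\infty)\times\Gamma,
\end{array}\right.
\end{equation}
where $\mu,\lambda+\mu,\kappa>0$ and $\alpha\in\mathbb R\setminus\{0\}$. Let $c=\sqrt{(\lambda+2\mu)/\mu}>1$ be the ratio of the two wave speeds. The Poisson ratio $\lambda/(2\lambda+2\mu)$ is at most $1/3$ if and only if $c\le2$. After rescaling $t$ and $u$ we may assume that $\mu=1$. The Lam\'e operator is then
\[
\Lm=-\Delta-(c^2-1)\nabla\Div,\qquad D(\Lm)=(H^2(\Omega)\cap H^1_0(\Omega))^3 .
\]

\subsection{Novelty and Challenges}

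Our starting point is the argument by which Avalos, Geredeli and Muha \cite{AGM} exclude imaginary spectrum for a multilayered heat-wave system. Along an approximate eigensequence, they use the thermal dissipation to make the Dirichlet data of the wave small. They remove these data with a Dirichlet map, control the normal derivative by a wave multiplier, and arrive at an overdetermined eigenvalue problem. We carry out this scheme as the frequency $\beta$ tends to infinity, with a Dirichlet map that depends on $\beta$. The limit is a high-frequency form of \eqref{over}, which confines the energy to billiard rays lying in a plane.

In contrast with \cite{AGM}, the limit problem has nontrivial solutions. They cannot be removed by perturbing $\Omega$, because a periodic ray with at most three vertices is always planar. We exclude concentration on such rays by following the polarization with precision $o(\beta^{-1/2})$, which is enough to contradict the uncertainty principle. The main difficulty in reaching the optimal exponent is total reflection. There the pressure wave is a boundary layer, the dissipation does not control its trace with this precision, and the resulting phase shifts have to be kept in the calculation. The argument succeeds if at least one reflection is not total. A triangle with three total reflections can exist only if $c>2$. Two constructions of quasimodes show that the exponents and the threshold are exact.

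Several tools come from elsewhere. We use defect measures for the Lam\'e system in the spirit of \cite{BL}, and multijet transversality for billiards as in \cite{PS}. The quasimodes are built from Airy boundary layers \cite{BB}, expansions with operator-valued symbols \cite{PST}, and Gaussian beams \cite{Ral}.

\subsection{Notation}

The norms of $L^2(\Omega)$ and $L^2(\Gamma)$ are $\|\cdot\|$ and $\|\cdot\|_\Gamma$. For small $h>0$ we put $\|f\|_m=\sum_{|j|\le m}\|(h\partial)^jf\|$. We write $D=-i\partial$, and $\Op$ is a semiclassical quantization on $\Gamma$ \cite{Zw}. The dot product is bilinear. Constants implicit in $\lesssim$ and $\asymp$ do not depend on time or frequency.

The \emph{inward} unit normal is $n$, and near $\Gamma$ we write $x=y+sn(y)$ with $y\in\Gamma$. The second fundamental form is $K$, and \emph{strictly convex} means $K>0$. For a fixed smooth $\Omega_0$, the boundary restrictions of smooth embeddings of $\overline{\Omega}_0$ form an open subset of $C^\infty(\partial\Omega_0,\mathbb R^3)$. A property of domains is \emph{generic} if, for every $\Omega_0$, it holds on a residual subset of this Baire space. The subset may depend on $c$.

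A \emph{ray} is a complete generalized billiard trajectory \cite[\S24.3]{Hor}. If no line has contact of infinite order with $\Gamma$, rays are determined by their initial data, and are locally finite unions of segments and geodesic arcs of $\Gamma$. A reflection is described by a point $(y,\eta)\in T^*\Gamma\simeq T\Gamma$ with $|\eta|=\sin\vartheta<1$, where $\vartheta$ is the angle of incidence. The incoming and outgoing directions are $\xi^-$ and $\xi^+$, where
\[
\xi^\pm=\eta\pm rn,\qquad r=\sqrt{1-|\eta|^2}.
\]
The billiard map is $\mathcal B$. A reflection is \emph{partial}, \emph{critical} or \emph{total} according as $|\eta|<1/c$, $|\eta|=1/c$ or $|\eta|>1/c$. At a total reflection we put
\begin{equation}\label{Pi}
\zeta=\eta+i\sqrt{|\eta|^2-c^{-2}}\;n,\qquad
\Pi a=a-\frac{\xi^+\cdot a}{\xi^+\cdot\zeta}\,\zeta,\qquad
\varrho=\frac{\xi^-\cdot\zeta}{\xi^+\cdot\zeta}.
\end{equation}
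If $e$ is a unit normal to the plane of incidence, then
\begin{equation}\label{rho}
\Pi e=e,\qquad \Pi(e\times\xi^-)=\varrho\,e\times\xi^+,\qquad
\varrho=e^{-i\varpi}\ \text{ with }\ 0<\varpi<\pi-2\vartheta .
\end{equation}
Indeed, $(\xi^--\varrho\xi^+)\cdot\zeta=0$, so $e\times(\xi^--\varrho\xi^+)$ is a multiple of $\zeta$. Also $\tan(\varpi/2)=r\sqrt{|\eta|^2-c^{-2}}/|\eta|^2<\cot\vartheta$.

\section{Main Results}

\subsection{The Thermoelastic Generator}

Let $\mathbf H=H_0^1(\Omega)^3\times L^2(\Omega)^3\times L^2(\Omega)$, with $\|[u,v,\theta]\|_{\mathbf H}^2=\|\Lm^{1/2}u\|^2+\|v\|^2+\|\theta\|^2$. For $\Phi=[u,u_t,\theta]$, system \eqref{sys} reads $\Phi'=\A\Phi$, where
\[
\A=\begin{bmatrix}0&I&0\\-\Lm&0&-\alpha\nabla\\0&-\alpha\Div&\kappa\Delta\end{bmatrix},\qquad
D(\A)=D(\Lm)\times H_0^1(\Omega)^3\times(H^2(\Omega)\cap H^1_0(\Omega)).
\]
It is classical that $\A$ has a compact inverse and generates a contraction semigroup, with
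\begin{equation}\label{diss}
\operatorname{Re}(\A\Phi,\Phi)_{\mathbf H}=-\kappa\|\nabla\theta\|^2 .
\end{equation}
The optimal rate of energy decay for data in $D(\A)$ is the nonincreasing function
\[
\mathcal E(t)=\|e^{\A t}\A^{-1}\|^2=\sup\big\{\|e^{\A t}\Phi_0\|_{\mathbf H}^2:\ \|\A\Phi_0\|_{\mathbf H}\le1\big\},\qquad t\ge1 .
\]

Our first result limits this rate in every strictly convex body.

\begin{theorem}\label{T1}
If $\Omega$ is strictly convex, then $\mathcal E(t)\gtrsim t^{-2}$.
\end{theorem}

The second result says when the rate $t^{-2}$ is attained. It needs no convexity. A \emph{totally reflected triangle} is a periodic ray with three reflections, all of them total.

\begin{theorem}\label{T2}
The following holds for a generic $\Omega$. Put $\gamma=1$ if $\Omega$ has no totally reflected triangle, and $\gamma=2$ otherwise. Then $\sigma(\A)\cap i\mathbb R=\emptyset$, and
\[
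\|(i\beta-\A)^{-1}\|\lesssim(1+|\beta|)^\gamma\quad(\beta\in\mathbb R),\qquad \mathcal E(t)\lesssim t^{-2/\gamma}.
\]
\end{theorem}

The third result shows that both exponents are optimal, and locates the transition between them.

\begin{theorem}\label{T3}
(i) If the Poisson ratio is at most $1/3$, then $\mathcal E(t)\lesssim t^{-2}$ for a generic domain, and $\mathcal E(t)\asymp t^{-2}$ for a generic strictly convex domain.

(ii) If the Poisson ratio exceeds $1/3$, then every neighborhood of the unit ball contains a nonempty open set of strictly convex domains in which, generically, $\mathcal E(t)\asymp t^{-1}$.
\end{theorem}

\begin{remark}
The upper bounds cannot hold for all domains. In a solid of revolution the torsional modes solve \eqref{over}, and they do not decay.
\end{remark}

\begin{remark}
For a generic strictly convex body, the proofs determine the rate if there is no totally reflected triangle, or if there is one which is elliptic and nonresonant (Proposition \ref{beam}). In the remaining cases, which require $c>2$, we obtain only $t^{-2}\lesssim\mathcal E(t)\lesssim t^{-1}$.
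\end{remark}

\section{The Universal Lower Bound -- Proof of Theorem \ref{T1}}

Both lower bounds rest on the following lemma.

\begin{lemma}\label{quasi}
Let $\gamma\in\{1,2\}$, and let $\beta_j\to\infty$ with $\beta_{j+1}\lesssim\beta_j$. Suppose that $w_j\in D(\Lm)$ satisfy
\[
\|w_j\|=1,\qquad\|(\Lm-\beta_j^2)w_j\|\lesssim\beta_j^{-2},\qquad\|\Div w_j\|_{H^{-1}(\Omega)}^2\lesssim\beta_j^{-\gamma}.
\]
Then $\mathcal E(t)\gtrsim t^{-2/\gamma}$.
\end{lemma}

\begin{proof}
Omit the index and put $\Phi_0=[w/(i\beta),w,0]$. Then $\|\Phi_0\|_{\mathbf H}\ge1$, $\|\A\Phi_0\|_{\mathbf H}\lesssim\beta$, and $(\A-i\beta)\Phi_0=[0,O(\beta^{-3}),-\alpha\Div w]$. By \eqref{diss}, the difference $Z=e^{\A t}\Phi_0-e^{i\beta t}\Phi_0$ and its third component $Z_3$ satisfy
\[
\tfrac12\tfrac{d}{dt}\|Z\|_{\mathbf H}^2+\kappa\|\nabla Z_3\|^2\le C\beta^{-3}\|Z\|_{\mathbf H}+C\beta^{-\gamma/2}\|\nabla Z_3\|.
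\]
Hence $\|Z(t)\|^2_{\mathbf H}\lesssim t\beta^{-\gamma}+t^2\beta^{-6}$. For a small fixed $c_0>0$ and $t\le c_0\beta^\gamma$ we get $\|Z(t)\|_{\mathbf H}\le1/2$, and so $\mathcal E(t)\gtrsim\beta^{-2}$. Given $t$, take the first $j$ with $t\le c_0\beta_j^\gamma$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{T1}.} We construct shear waves that cling to $\Gamma$. Put $\delta=h^{1/3}$, $\sigma=s/\delta^2$ and $\varsigma=s/h$.

\step{Step 1 (The ansatz).} We seek formal symbols on $T^*\Gamma\setminus0$,
\[
a=\sum_{j\ge0}\delta^ja_j(y,\eta,\sigma),\qquad b=\sum_{j\ge1}\delta^jb_j(y,\eta,\varsigma),\qquad H=|\eta|^2I+\delta^2\sum_{j\ge0}\delta^jH_j(y,\eta).
\]
They are matrices of sizes $3\times2$, $1\times2$ and $2\times2$. Each $a_j$ is a Schwartz function of $\sigma\ge0$. Each $b_j$ is a polynomial in $\varsigma$ times $e^{-r_0\varsigma}$, where $r_0=|\eta|\sqrt{1-c^{-2}}$. With $\#$ denoting composition of symbols, and all coefficients expanded in Taylor series in $s$, we require
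\begin{gather}
(-h^2\Delta)\#a=a\#H,\qquad (h\Div)\#a=0,\label{w1}\\
(-c^2h^2\Delta)\#b=b\#H,\qquad \big(a+(hD_x)\#b\big)\big|_{s=0}=0.\label{w2}
\end{gather}
In the variable $\sigma$,
\[
-h^2\Delta=|\eta|^2+\delta^2\mathcal A+O(\delta^3),\qquad \mathcal A=D_\sigma^2+2K(\eta,\eta)\sigma .
\]
Since $K>0$, the Dirichlet realization of $\mathcal A$ on the half-line has compact resolvent. Its lowest eigenvalue $E(y,\eta)$ is simple, with a real normalized Airy eigenfunction $\phi$ that is smooth in $(y,\eta)$. Use the global frame $\eta/|\eta|$, $e=n\times\eta/|\eta|$, $n$. Let $a_0$ have the columns $\phi e$ and $\phi n$, and let $H_0=EI$. This solves \eqref{w1}--\eqref{w2} at leading order.

\step{Step 2 (The recursion).} Let $j\ge1$, and call a quantity known if it is determined by terms of index less than $j$.

At order $\delta^j$, the second equation in \eqref{w1} says that $\eta\cdot a_j$ is known. The first equation in \eqref{w2} says that $(D_\varsigma^2+r_0^2)b_j$ is known. This determines $b_j$ up to its boundary value $b_j(0)$. The second equation in \eqref{w2} then says that
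\[
a_j(0)+(\eta+ir_0n)\,b_j(0)
\]
is known. Its $\eta$-component fixes $b_j(0)$. Its other components fix the boundary value of the $2\times2$ matrix $a_j^\perp$ with rows $e\cdot a_j$ and $n\cdot a_j$.

At order $\delta^{j+2}$, the $e$- and $n$-components of the first equation in \eqref{w1} say that $(\mathcal A-E)a_j^\perp-\phi H_j$ is a known Schwartz function. By the Fredholm alternative, there is exactly one $H_j$ for which this equation has a Schwartz solution with the prescribed boundary value. We take the solution orthogonal to $\phi$.

It remains to check the $\eta$-component. The residual $(-h^2\Delta)\#a-a\#H$ is annihilated by $h\Div$, because $a$ is. Its first nonzero coefficient would therefore be orthogonal to $\eta$, as well as to $e$ and $n$. So the residual vanishes.

\step{Step 3 (A real frequency).} Sum the series asymptotically. Multiply $a$, $b$ and $H-|\eta|^2I$ by a function in $C_c^\infty(T^*\Gamma\setminus0)$ equal to $1$ near the closure of $\mathcal U=\{1/2<|\eta|<2\}$. With a collar cutoff $\chi$, define
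\[
\mathcal W=\delta^{-1}\chi(s)\big(\Op(a)+hD_x\Op(b)\big):\ L^2(\Gamma)^2\to L^2(\Omega)^3,
\]
and correct it by $O(h^\infty)$ so that its range lies in $D(\Lm)$. The operator $\Lm$ acts as $-\Delta$ on solenoidal fields and as $-c^2\Delta$ on gradients. Hence $h^2\Lm\mathcal W=\mathcal W\Op(H)+O(h^\infty)$ microlocally on $\mathcal U$.

The first term of $\mathcal W$ is solenoidal on $\mathcal U$ up to $O(h^\infty)$. The second has norm $O(h^{1/2})$, because $b=O(\delta)$ and its layer has width $h$. Integration in $s$ shows that $\mathcal W^*\mathcal W$ is pseudodifferential, with symbol $I+O(\delta)$ near $\overline{\mathcal U}$.

Choose a self-adjoint pseudodifferential operator $G=I+O(\delta)$ that equals $\mathcal W^*\mathcal W$ microlocally on $\mathcal U$, with $G-I$ compactly microlocalized. Since $\mathcal W^*\Lm\mathcal W$ is symmetric, the operator $T=G^{1/2}\Op(H)G^{-1/2}$ satisfies $T=T^*+O(h^\infty)$ on $\mathcal U$. Moreover,
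\[
\tfrac12(T+T^*)=-h^2\Delta_\Gamma+O(\delta)
\]
is self-adjoint with compact resolvent. By Weyl's law for $\Delta_\Gamma$, it has an eigenvalue $E_h\to1$. By ellipticity, a normalized eigenfunction $\psi$ is microlocalized on $|\eta|=1$. Therefore $w=\mathcal WG^{-1/2}\psi$ satisfies
\[
\|w\|\to1,\qquad\|(h^2\Lm-E_h)w\|=O(h^\infty),\qquad\|\Div w\|_{H^{-1}(\Omega)}\lesssim h^{1/2}.
\]
Take $h=1/j$ and apply Lemma \ref{quasi} with $\gamma=1$. \rule{0.5em}{0.5em}

\section{Rational Decay -- Proof of Theorem \ref{T2}}

The decay will follow from this resolvent criterion.

\begin{theorem}[\cite{BT}]\label{BT}
Let $\A$ generate a bounded $C_0$-semigroup on a Hilbert space, with $\sigma(\A)\cap i\mathbb R=\emptyset$, and let $\gamma>0$. If $\|(i\beta-\A)^{-1}\|=O(|\beta|^\gamma)$ as $|\beta|\to\infty$, then $\|e^{\A t}\A^{-1}\|=O(t^{-1/\gamma})$.
\end{theorem}

\subsection{Planar Rays in a Generic Domain}

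A ray is \emph{planar} if it lies in a plane. We denote a unit normal of that plane by $e$. Three kinds of periodic planar rays will occur, with $N$ reflections per period:
\begin{itemize}
\item a \emph{chord} $x_0,x_1$, with both reflections normal ($N=2$);
\item a \emph{V-ray} $x_0,x_1,x_2,x_1$, with normal reflections at $x_0,x_2$ and an oblique one at $x_1$ ($N=4$);
\item a \emph{triangle} $x_0,x_1,x_2$ ($N=3$).
\end{itemize}
Let $\rho_0\in T^*\Gamma$ be the reflection at $x_0$, and put $\rho_m=\mathcal B^m\rho_0$. For $\rho$ near $\rho_0$ write $\mathcal B^m\rho=(x_m,\eta_m)$, and let $\xi_m$ be the direction from $x_m$ to $x_{m+1}$. We regard these quantities, and the factors $\varrho_m$ at total reflections, as functions of $\rho$. Their differentials are taken at $\rho_0$. Let $V$ be the complexified tangent space of $T^*\Gamma$ at $\rho_0$, and let $P=d\mathcal B^N:V\to V$.

For a triangle, we start at a partial reflection if there is one. Let $p\in\{1,2,3\}$ be the index of the next partial reflection, with $p=3$ if there is none. Let $e_m$ be the unit normal, close to $e$, of the plane of incidence at $x_m$. Define the small angles $\tau_m$ and the function $Q$ by
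\begin{equation}\label{Q}
e_m=\cos\tau_m\;e_{m+1}+\sin\tau_m\;e_{m+1}\times\xi_m,\qquad
Q=\sum_{m=0}^{p-1}\varrho_{m+1}\cdots\varrho_{p-1}\,\tau_m ,
\end{equation}
where an empty product is $1$.

\begin{proposition}\label{gen}
A generic $\Omega$ has the following properties.
\begin{itemize}
\item[(G1)] The scalar Dirichlet Laplacian has simple spectrum, and no line has contact of infinite order with $\Gamma$.
\item[(G2)] Every planar ray is a chord, a V-ray or a triangle. It meets $\Gamma$ only at its vertices and has no critical reflection.
\item[(G3)] For each such ray, $P$ has four distinct eigenvalues, none equal to $1$. Each eigenvector $J$ satisfies:
\begin{itemize}
\item for a chord, $d\eta_0(J)$ and $d\eta_1(J)$ are linearly independent;
\item for a V-ray, $e\cdot d\eta_0(J)\ne0$ and $(e\times\xi_0)\cdot d\eta_0(J)\ne0$;
\item for a triangle, $dQ(J)\ne0$.
\end{itemize}
For a V-ray with total reflection at $x_1$, the maps $P$ and $\varrho_1^2P$ have no common eigenvalue.
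\end{itemize}
\end{proposition}

\begin{proof}
Generic simplicity of the spectrum is the theorem of Micheletti and Uhlenbeck \cite{Mic,Uhl}. For the rest we use the multijet transversality theorem \cite[Theorem II.4.13]{GG}, in the following form. Suppose a set of $k$-fold multijets is semialgebraic in local coordinates and has codimension greater than $2k$. Then a generic embedded surface avoids it at all $k$-tuples of distinct points.

\step{Step 1 (Planar rays are periodic).} In orthonormal coordinates, write $\Gamma$ locally as a graph $X_3=g(X_1,X_2)$ with $g(0)=0$ and $dg(0)=0$. Consider the two systems
\[
\partial_1^jg(0)=0\quad(2\le j\le5);\qquad\qquad\partial_1^j\partial_2g(0)=0\quad(1\le j\le4).
\]
Each has four conditions, and the $X_1$-axis has one degree of freedom. So each defines a set of jets of codimension at least $3$, and generically neither occurs. Excluding the first system completes (G1).

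For a plane $Y$, let $Z_Y$ be the compact set of points of $Y\cap\Gamma$ at which $n$ is parallel to $Y$. At an accumulation point of $Z_Y$ we may take $Y=\{X_2=0\}$. The zeros of $\partial_2g(\cdot,0)$ then accumulate at $0$, which gives the second system. Hence every $Z_Y$ is finite.

The reflection points of a ray in $Y$ belong to $Z_Y$. A geodesic arc of the ray would also lie in $Z_Y$, since its acceleration is normal to $\Gamma$ and is nonzero on a dense set. So the ray is a broken line with vertices in a finite set. By uniqueness of rays, it is periodic.

\step{Step 2 (Proof of (G2)).} Suppose the ray has $k$ distinct vertices. The reflection law expresses the normal at each vertex through the positions of the vertices, in one of finitely many ways. These are $2k$ independent conditions on the $1$-jets. Hence any further condition on the positions is generically excluded. This rules out $k\ge4$ coplanar vertices, three collinear vertices, and critical angles. A tangency inside a link adds one point and three conditions, so it is excluded too.

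Two vertices give a chord. Three vertices without a normal reflection give a triangle. Suppose instead that there are three vertices and that the link $x_0x_1$ is normal at $x_0$. The link $x_0x_2$ cannot occur, since its reflection at $x_0$ points to no vertex. The ray is then a V-ray.

\step{Step 3 (Proof of (G3)).} Fix the vertices and their normals. For $J\in V$, let $y_m\in\mathbb C^2$ consist of the components of $dx_m(J)$ along $(-1)^me\times\xi_m$ and $e$. With $L_m=|x_{m+1}-x_m|$, the linearized reflection law is
\begin{equation}\label{jac}
\frac{y_{m+1}-y_m}{L_m}-\frac{y_m-y_{m-1}}{L_{m-1}}=A_my_m .
\end{equation}
Here $A_m$ is the symmetric matrix of the form $-2\cos\vartheta_m\,K(dx_m,dx_m)$ in the coordinates $y_m$. The matrices at distinct vertices are free parameters of the $2$-jets. For a V-ray, $A_3=A_1$. With $\Sigma=\operatorname{diag}(-1,1)$, the equation $PJ=\Lambda J$ means $y_{m+N}=\Lambda\Sigma^Ny_m$.

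At a normal reflection, $\eta_m=(\xi_{m-1}+\xi_m)/2$ gives
\begin{equation}\label{deta}
d\eta_m(J)=(y_{m+1}-y_{m-1})/(2L_m).
\end{equation}
For a triangle, $\tau_m$ is a nonvanishing multiple of the signed volume of the tetrahedron with vertices $x_{m-1},\dots,x_{m+2}$, and $x_{m+2}=x_{m-1}$ at $\rho_0$. Thus $d\tau_m$ is a nonzero multiple of $e\cdot(dx_{m+2}-dx_{m-1})$. For an eigenvector it follows that
\begin{equation}\label{dQ}
dQ(J)=(\Lambda-1)\sum_{m=0}^{p-1}c_m\,y_{m-1}^{(2)},
\end{equation}
where $y^{(2)}$ is the second component and the $c_m\ne0$ depend only on the vertices and on $c$.

In the coordinates $(y_0,y_{-1})$, condition (G3) is the nonvanishing of finitely many polynomials in the entries of the $A_m$. These are a discriminant, $\det(P-I)$, a resultant, and determinants of the form $\det(l,lP,lP^2,lP^3)$ for linear forms $l$. For a chord, the last is replaced by the determinant of $d\eta_0,\dots,d\eta_7\in\operatorname{Hom}(V,\mathbb C^2)$. It therefore suffices to find one choice of the $A_m$ for which (G3) holds. The failure of (G3) is then a semialgebraic condition of total codimension at least $2k+1$.

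Let $B=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and let $t$ be large. Take $A_0=tB$, and take $A_m=tI$ at the other vertices, except that $A_1=t\Sigma$ for a chord. Put $C=B$ for a V-ray and $C=\Sigma B$ otherwise. The eigenvalues of $C$ are real, nonzero and of different moduli. Each eigenvector of $C$ has two nonzero components.

After division by $t$, the matrix taking $(y_m,y_{m-1})$ to $(y_{m+1},y_m)$ tends to $\operatorname{diag}(L_mA_m/t,0)$. So $t^{-N}P$ tends to a positive multiple of $\operatorname{diag}(C,0)$. The same holds for $t^{-N}P^{-1}$ in the coordinates $(y_0,y_1)$. Thus $P$ has two eigenvalues of order $t^N$ and two of order $t^{-N}$, with four different moduli. Since $|\varrho_1|=1$ and $\varrho_1^2\ne1$ by \eqref{rho}, the spectral conditions hold.

For an eigenvector of $P$, the ratios $|y_{m+1}|/|y_m|$ are all of order $t$ or all of order $1/t$. The direction of each $y_m$ tends to that of $v$ or $\Sigma v$, where $v$ is an eigenvector of $C$. For a chord these two independent directions alternate. So in \eqref{deta} and \eqref{dQ} a single term dominates, and the remaining conditions follow.
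\end{proof}

Since $1$ is not an eigenvalue of $P$, each planar ray is isolated among the periodic rays with the same $N$. Under (G1)--(G3) there are therefore at most countably many planar rays.

\subsection{Facts on the Helmholtz Equation}

We use two standard results. The first is the propagation theorem for semiclassical measures; see \cite{GL}, \cite{BL} and \cite[\S4]{GSW}.

\begin{proposition}\label{prop}
Assume that no line has contact of infinite order with $\Gamma$. Let $\phi_h\in H^2\cap H^1_0(\Omega)$ be bounded in $L^2$, with $\|(h^2\Delta+1)\phi_h\|=o(h)$. Suppose that the extensions of $\phi_h$ by zero have a semiclassical measure. This measure is carried by $\overline\Omega\times S^2$, has mass $\lim\|\phi_h\|^2$, does not charge the transversal directions over $\Gamma$, and is invariant under the generalized billiard flow.
\end{proposition}

The second describes Cauchy data away from $|\eta|=1$, and involves no boundary condition. We say that $g=O(M)$ \emph{near} $\rho\in T^*\Gamma$ if $\|\Op(b)g\|_\Gamma=O(M)$ for all $b$ supported in a fixed neighborhood of $\rho$. Near a point with $|\eta|<1$, the outgoing and incoming parts of $\phi$ are
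\[
\phi^\pm=\tfrac12\big(\phi\pm\Op(r^{-1})hD_s\phi\big)\big|_\Gamma .
\]

\begin{proposition}\label{cauchy}
Let $\|\phi\|_2\le M$ and $\|(h^2\Delta+1)\phi\|\le hM'$, where $M'\lesssim M$.
\begin{itemize}
\item[(a)] Near a point with $|\eta|<1$, we have $\phi^\pm=O(M)$.
\item[(b)] Suppose the link from $\rho$ to $\mathcal B\rho$ meets $\Gamma$ only at its ends, transversally. Then $\phi^-=F\phi^++O(M'+hM)$ near $\mathcal B\rho$. Here $F$ is a bounded, microlocally invertible Fourier integral operator that quantizes $\mathcal B$ and does not depend on $\phi$. If $M=O(1)$, $M'=o(1)$ and $\phi^+=o(1)$ near $\rho$, the semiclassical measures of $\phi$ vanish near the open link.
\item[(c)] Near a point with $|\eta|>1$, we have $hD_s\phi|_\Gamma=\Op(i\sqrt{|\eta|^2-1})\,\phi|_\Gamma+O(h^{1/2}M)$.
\end{itemize}
\end{proposition}

We recall where the error terms come from; see \cite{Tay}, \cite[\S24.2]{Hor} and \cite[Chapters 10--12]{Zw}. For $|\eta|<1$, the operator $-h^2\Delta-1$ factors microlocally, in either order, into first-order operators $hD_s-\Lambda_\pm(s)$, where $\Lambda_\pm(0)$ has principal symbol $\pm r$. The function $(hD_s-\Lambda_\mp)\phi$ solves a first-order hyperbolic equation with source $O(hM')$. The energy estimate gives (a), and shows that the trace of this function is $\pm2\Op(r)\phi^\pm+O(hM)$. Duhamel's formula, continued along the link, gives (b). For $|\eta|>1$ the factors are $hD_s\pm i\Lambda$ with $\Lambda$ positive and elliptic. The localized function $q=(hD_s-i\Lambda)\Op(b)\phi$ satisfies $(h\partial_s-\Lambda)q=O(hM)$. Pairing with $q$ gives $h\|q\|_\Gamma^2+\|q\|^2\lesssim h^2M^2$, which is (c).

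The next lemma is our high-frequency form of the Dirichlet map and multiplier step of \cite{AGM}.

\begin{lemma}\label{dir}
For smooth $g$, let $\mathcal D_hg=\psi$ solve $(h^2\Delta+1+ih)\psi=0$ in $\Omega$ with $\psi|_\Gamma=g$. Then $\|\mathcal D_hg\|\lesssim\|g\|_\Gamma$.
\end{lemma}

\begin{proof}
Let $\phi\in H^2\cap H_0^1(\Omega)$ solve $(h^2\Delta+1-ih)\phi=h\psi$. Pairing with $\phi$ and taking imaginary and real parts gives $\|\phi\|_1\lesssim\|\psi\|$. The Rellich identity, for a smooth vector field that extends $n$, gives
\[
\|h\partial_n\phi\|_\Gamma^2\lesssim\|\phi\|_1^2+h^{-1}\|(h^2\Delta+1)\phi\|\,\|\phi\|_1\lesssim\|\psi\|^2 .
\]
By Green's formula, $\|\psi\|^2\le\|g\|_\Gamma\|h\partial_n\phi\|_\Gamma$.
\end{proof}

\subsection{Spectral Analysis of the Generator}

\begin{proposition}\label{axis}
Under (G1), $\sigma(\A)\cap i\mathbb R=\emptyset$.
\end{proposition}

\begin{proof}
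Since $\A^{-1}$ is compact, it suffices to consider $\A[u,v,\theta]=i\beta[u,v,\theta]$ with $\beta\ne0$. By \eqref{diss}, $\theta=0$, so $v$ solves \eqref{over}. We conclude by a known argument (see \cite{LZ}). Simplicity gives $v=\phi\,a$ with a real eigenfunction $\phi$ and $a\in\mathbb C^3$. Then $a\cdot\nabla\phi=0$, and the boundary condition forces $\operatorname{Re}a=\operatorname{Im}a=0$. Hence $v=0$ and $u=0$.
\end{proof}

\begin{lemma}\label{res}
Assume (G1)--(G3), and let $\gamma$ be as in Theorem \ref{T2}. Then $\|(i\beta-\A)^{-1}\|=O(|\beta|^\gamma)$ as $|\beta|\to\infty$.
\end{lemma}

\noindent\textbf{Proof.} By conjugation it suffices to treat $\beta>0$. If the bound fails, there are sequences $\beta=1/h\to\infty$ and $\Phi=[u,v,\theta]\in D(\A)$ such that
\[
\|\Phi\|_{\mathbf H}=1,\qquad(i\beta-\A)\Phi=\Phi^*=[u^*,v^*,\theta^*],\qquad\|\Phi^*\|_{\mathbf H}=o(h^\gamma).
\]
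We reach a contradiction in five steps.

\step{STEP 1 (The heat component).} By \eqref{diss},
\begin{equation}\label{eps}
\varepsilon:=\|\nabla\theta\|+\|\Phi^*\|_{\mathbf H}+h^2=o(h^{\gamma/2}).
\end{equation}
With $S=\Lm^{1/2}$, the first two resolvent equations give
\[
i(\beta\mp S)(v\pm iSu)=v^*-\alpha\nabla\theta\pm iSu^*=O(\varepsilon)\quad\text{in }L^2 .
\]
Put $w=\frac12\mathbf 1_{[\beta-1,\beta+1]}(S)(v+iSu)$ and $f=(1-h^2\Lm)w$. The spectral theorem and elliptic regularity yield, for every $m$,
\begin{equation}\label{wf}
\|w-v\|\lesssim\varepsilon,\qquad\|w\|^2\to\tfrac12,\qquad\|w\|_m\lesssim1,\qquad\|f\|_m\lesssim h\varepsilon .
\end{equation}
Let $d=h\Div w$. Then
\begin{equation}\label{deq}
(h^2\Delta+1)w+(c^2-1)h\nabla d=f,\qquad(c^2h^2\Delta+1)d=h\Div f .
\end{equation}
The heat equation $i\beta\theta-\kappa\Delta\theta+\alpha\Div v=\theta^*$ and \eqref{wf} give
\begin{equation}\label{weak}
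|(d,\varphi)|\lesssim\varepsilon\|\varphi\|_1\qquad\text{for all }\varphi\in H_0^1(\Omega).
\end{equation}

\step{STEP 2 (The dilatation).} We claim that
\begin{equation}\label{d2}
\|d\|_2\lesssim\varepsilon .
\end{equation}
Let $B=\chi(s)(1-\psi(h^2\Delta_\Gamma))$, where $\chi$ is a collar cutoff and $\psi\in C_c^\infty(\mathbb R)$ equals $1$ on a large interval around $0$. Then $\|h\nabla Bw\|^2\ge2\|Bw\|^2$, so $h^2\Lm-1$ is coercive on $Bw$. Regularity for the Dirichlet problem gives
\[
\|Bw\|_3\lesssim\|(h^2\Lm-1)Bw\|_1\lesssim\|f\|_1+h\|B'w\|_3+O(h^\infty),
\]
where $B'$ is a cutoff of the same kind with larger support. The same estimate gives $\|B'w\|_3\lesssim h$. Hence $\|Bw\|_3+\|Bd\|_2\lesssim h\varepsilon+h^2\lesssim\varepsilon$.

Now split $d|_\Gamma=(Bd)|_\Gamma+\psi(h^2\Delta_\Gamma)(d|_\Gamma)$. The elliptic estimate for $1-h^2\Delta$ with Dirichlet data, together with \eqref{deq}, gives $\|d\|_2\lesssim\|d\|+\varepsilon+h^{1/2}\|d\|_\Gamma$. Since $h\|d\|^2_\Gamma\lesssim\|d\|\,\|d\|_1$, we obtain
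\begin{equation}\label{d0}
\|d\|_2\lesssim\|d\|+\varepsilon .
\end{equation}
For a small fixed $\delta>0$, take $\varphi=\min\{1,\operatorname{dist}(x,\Gamma)/(\delta h)\}\,d$ in \eqref{weak}. By the trace inequality, the integral of $|d|^2$ over $\{s<\delta h\}$ is at most $C\delta\|d\|_1^2$. So $\|d\|^2\le C_\delta\varepsilon\|d\|_1+C\delta\|d\|_1^2$. With \eqref{d0}, this proves \eqref{d2}.

\step{STEP 3 (Reduction to planar rays).} Define the shear wave $W=w+c^2h\nabla d$. By \eqref{deq},
\begin{equation}\label{W}
(h^2\Delta+1)W=f+h^2\nabla\Div f,\qquad h\Div W=h\Div f,\qquad W|_\Gamma=c^2h\nabla d|_\Gamma .
\end{equation}
The first two right-hand sides are $O(h\varepsilon)$ in every norm $\|\cdot\|_m$. By \eqref{d2} and the trace inequality,
\begin{equation}\label{Wtr}
\|W-w\|\lesssim\varepsilon,\qquad\|W\|_\Gamma+\|d\|_\Gamma\lesssim h^{-1/2}\varepsilon=o(h^{(\gamma-1)/2}).
\end{equation}
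Set $z=W-\mathcal D_h(W|_\Gamma)$. Lemma \ref{dir} gives
\[
z|_\Gamma=0,\qquad\|(h^2\Delta+1)z\|=o(h),\qquad\|z-W\|=o(1).
\]
Along a subsequence, the zero extensions of $w$, $W$ and $z$ thus have the same matrix-valued semiclassical measure. Write it as $G\,\mathsf m$, where $\mathsf m$ is its trace and $\operatorname{tr}G=1$. Apply Proposition \ref{prop} to all constant linear combinations of the components of $z$. It shows that $\mathsf m$ has mass $1/2$, and that $\mathsf m$ and $G\,\mathsf m$ are invariant.

Because $w|_\Gamma=0$, applying $h\Div$ to the extension of $w$ gives the extension of $d$, which tends to zero in $L^2(\mathbb R^3)$. Hence $G\xi=0$ holds $\mathsf m$-almost everywhere, including over $\Gamma$. By invariance and Fubini's theorem, for almost every $(x,\xi)$ the ray $x(t)$ through this point satisfies $G(x,\xi)\dot x(t)=0$ for almost all $t$. Since $G\neq0$, the ray is planar.

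So $\mathsf m$ is carried by countably many planar rays, and one of them has positive mass. We fix that ray.

\step{STEP 4 (The reflection laws).} We write $\equiv$ for equality up to $o(h^{1/2})$ near a given $\rho_m$. By Proposition \ref{cauchy}(a), $W^\pm=O(1)$ there. So the $O(h)$ errors of the symbolic calculus can be ignored.

The traces of $h\Div W$, $hD_s(h\Div W)$ and $(h^2\Delta+1)W$ are $O(h^{1/2}\varepsilon)$. The first trace gives $\Op(\xi^+)\cdot W^++\Op(\xi^-)\cdot W^-\equiv0$. In the second, the third lets us replace $(hD_s)^2W$ by $\Op(r^2)W$. This gives $\Op(r\xi^+)\cdot W^+-\Op(r\xi^-)\cdot W^-\equiv0$. Therefore
\begin{equation}\label{pol}
\Op(\xi^\pm)\cdot W^\pm\equiv0 .
\end{equation}
Next apply Proposition \ref{cauchy} to $d$, with $ch$ in place of $h$ and with $M,M'$ of order $\varepsilon$.

At a \emph{partial} reflection, part (a) and \eqref{W} give $W|_\Gamma=O(\varepsilon)\equiv0$. Together with \eqref{pol}, this yields
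\begin{equation}\label{part}
W^+\equiv-W^-,\qquad n\cdot W^\pm\equiv0,\qquad\Op(\eta)\cdot W^\pm\equiv0 .
\end{equation}
At a \emph{total} reflection, part (c) gives $W^++W^-\equiv ic^2\Op(\zeta)(d|_\Gamma)$. Apply $\Op(\Pi)$ and use $\Pi\zeta=0$, \eqref{Wtr} and \eqref{pol}. We obtain
\begin{equation}\label{tot}
W^+\equiv-\Op(\Pi)W^- .
\end{equation}
If the ray is a totally reflected triangle, then $\gamma=2$, and \eqref{Wtr} gives $W|_\Gamma\equiv0$. In that case \eqref{part} is available at $x_0$, and we treat that vertex as partial. This is the only place where $\gamma=2$ is used.

\step{STEP 5 (The symbols that annihilate $W^+$).} Let $\mathcal R$ be the ring of germs of smooth complex functions at $\rho_0$, and let $\mathfrak m$ be its maximal ideal. The set
\[
\mathcal M=\{q\in\mathcal R^3:\ \Op(q)\cdot W^+\equiv0\text{ near }\rho_0\}
\]
is an $\mathcal R$-module. We claim that
\begin{equation}\label{mod}
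\mathfrak m\mathcal R^3\subset\mathcal M .
\end{equation}
Let $X\subset V^*\otimes\mathbb C^3$ be the space of differentials of those $q\in\mathcal M$ that vanish at $\rho_0$. Since $\mathfrak m$ is finitely generated, Nakayama's lemma reduces \eqref{mod} to the equality $X=V^*\otimes\mathbb C^3$. Note that $V^*\otimes q(\rho_0)\subset X$ for every $q\in\mathcal M$.

Put $R_m=I$ at partial reflections and $R_m=\Pi\circ\mathcal B^m$ at total ones. By \eqref{part}, both $n(x_0)$ and $\eta_0$ belong to $\mathcal M$. On each link, Proposition \ref{cauchy}(b) gives $W^-\equiv FW^+$ with a scalar operator $F$. Egorov's theorem and \eqref{part}--\eqref{tot} then show that
\begin{equation}\label{pull}
(R_{m-1}\cdots R_1)^Tn(x_m)\in\mathcal M,\qquad(R_{m-1}\cdots R_1)^T\eta_m\in\mathcal M
\end{equation}
whenever the $m$-th reflection is partial, $m\ge1$.

\emph{Chord.} The space $X$ contains $V^*\otimes n(x_0)$, as well as $d\eta_0\circ P^j$ and $d\eta_1\circ P^j$ for all $j\ge0$. The spectral projections of $P$ are polynomials in $P$. So $X$ contains $J^*\otimes d\eta_0(J)$ and $J^*\otimes d\eta_1(J)$, where $J$ runs through an eigenbasis and $J^*$ through the dual basis. By (G3), these elements span $V^*\otimes n(x_0)^\perp$.

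\emph{V-ray.} Again $V^*\otimes n(x_0)\subset X$. Put $e'=e\times\xi_0$, $l=e\cdot d\eta_0$ and $l'=e'\cdot d\eta_0$.

Suppose the reflection at $x_1$ is partial. Then $n(x_1)\in\mathcal M$, so $V^*\otimes e'\subset X$. By \eqref{pull} with $m=4j$, the space $X$ also contains $(lP^j)\otimes e$. These elements span $V^*\otimes e$ by (G3).

Suppose that it is total. By \eqref{rho}, at $\rho_0$ the matrix $R_{4j-1}\cdots R_1$ fixes $e$ and multiplies $e'$ by $\varrho_1^{2j}$. Hence
\[
(lP^j)\otimes e+\big(l'(\varrho_1^2P)^j\big)\otimes e'\in X\qquad(j\ge0).
\]
The eight eigenvalues of $P$ and $\varrho_1^2P$ are distinct, and neither $l$ nor $l'$ vanishes on an eigenvector. By the Vandermonde determinant, these elements span $V^*\otimes n(x_0)^\perp$.

\emph{Triangle.} The germs $n(x_0)$ and $\eta_0$ span $e_0^\perp$ at each point. By \eqref{pull} with $m=p$, the scalar germ
\[
\widetilde Q=n(x_p)\cdot R_{p-1}\cdots R_1e_0
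\]
therefore satisfies $\Op(\widetilde Q)W^+\equiv0$. Induction with \eqref{rho} and \eqref{Q} gives
\[
R_{p-1}\cdots R_1e_0=e_p+Q\;e_p\times\xi_{p-1}\quad\text{modulo }\mathfrak m^2\mathcal R^3 .
\]
Since the reflection at $x_p$ is oblique, $d\widetilde Q$ is a nonzero multiple of $dQ$. After one period, $W^+\equiv-F'\Op(R_3R_2R_1)W^+$, where the scalar operator $F'$ quantizes $\mathcal B^3$. Hence $\Op(\widetilde Q\circ\mathcal B^{-3j})W^+\equiv0$ for each $j\geq0$. By (G3), the forms $dQ\circ P^{-j}$ span $V^*$.

This proves \eqref{mod} in all three cases.

\step{Completion of the Proof of Lemma \ref{res}.} Take local coordinates on $\Gamma$ in which $\rho_0=(0,\eta^0)$. Let $g=\Op(b)W^+$, where $b$ has small support and equals $1$ near $\rho_0$. By \eqref{mod}, both $y_1g$ and $(hD_{y_1}-\eta^0_1)g$ are $o(h^{1/2})$ in $L^2(\mathbb R^2)$. Heisenberg's inequality gives
\[
h\|g\|_{L^2}^2\le2\|y_1g\|_{L^2}\,\|(hD_{y_1}-\eta_1^0)g\|_{L^2}=o(h).
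\]
So $W^+=o(1)$ near $\rho_0$. By Proposition \ref{cauchy}(b), $\mathsf m$ vanishes near the first open link. By invariance, it gives no mass to the ray. This contradicts the choice made in STEP 3. \rule{0.5em}{0.5em}

\medskip
\begin{proof}[Proof of Theorem \ref{T2}]
Propositions \ref{gen} and \ref{axis} and Lemma \ref{res} give the spectral statement and the resolvent bound. Theorem \ref{BT} gives the decay.
\end{proof}

\section{The Threshold -- Proof of Theorem \ref{T3}}

We first show that a stable totally reflected triangle does slow the decay.

\begin{proposition}\label{beam}
Let $\Omega$ be strictly convex, with a totally reflected triangle whose map $P$ has eigenvalues $e^{\pm i\omega_1},e^{\pm i\omega_2}$, where $\omega\in\mathbb R^2$. Put $\varrho_*=\varrho_0\varrho_1\varrho_2$, and assume that
\begin{equation}\label{NR}
e^{il\cdot\omega}\ne1\quad(l\in\mathbb Z^2\setminus\{0\}),\qquad e^{il\cdot\omega}\ne\varrho_*\quad(l\in\mathbb Z^2).
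\end{equation}
Then $\mathcal E(t)\gtrsim t^{-1}$.
\end{proposition}

\begin{proof}
We adapt Ralston's construction \cite{Ral}. All phases and amplitudes are first constructed as formal Taylor series, along a link or at a vertex.

\step{Step 1 (Phases).} By \eqref{NR}, $\mathcal B^3$ has a formal Birkhoff normal form at $\rho_0$. In the complex normal coordinates, the formal Lagrangian manifolds $\{z=0\}$ and $\{\bar z=0\}$ are invariant, and one of them is positive. It is the graph of the differential of a formal series on $\Gamma$ whose Hessian has positive definite imaginary part.

Starting from this series, solve the eikonal equation along the successive links $x_mx_{m+1}$. As in \cite{Ral}, we obtain phases $\varphi_m$ with
\[
\nabla\varphi_m\cdot\nabla\varphi_m=1,\qquad\operatorname{Im}\varphi_m\asymp(\text{distance to the line }x_mx_{m+1})^2,\qquad\varphi_m=\varphi_{m-1}\ \text{ on }\Gamma\text{ at }x_m .
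\]
Invariance of the Lagrangian gives $\varphi_3=\varphi_0+\ell$, where $\ell$ is the perimeter.

At $x_m$ we also solve $c^2\nabla\psi_m\cdot\nabla\psi_m=1$, with $\psi_m=\varphi_m$ on $\Gamma$ and with $\nabla\psi_m(x_m)$ equal to the vector $\zeta$ of \eqref{Pi}. This problem is noncharacteristic. Since the reflection is total,
\begin{equation}\label{psi}
\operatorname{Im}\psi_m\gtrsim s+|y-x_m|^2 .
\end{equation}

\step{Step 2 (Amplitudes).} Consider formal vector solutions $e^{i\beta\varphi_m}\sum_j\beta^{-j}a_j$ of $(\Delta+\beta^2)w=0$. By the transport equations, such a beam is determined by its amplitude on $\Gamma$ at $x_m$, and this amplitude is arbitrary. The divergence of the beam is a scalar beam with the same phase. So it vanishes along the link if it vanishes on $\Gamma$ at $x_m$.

To an incoming beam at $x_m$, with boundary amplitude $a^-$, we add two terms. One is an outgoing beam with boundary amplitude $a^+$. The other is a layer $\beta^{-1}D_x(e^{i\beta\psi_m}b_m)$, where $(c^2\Delta+\beta^2)(e^{i\beta\psi_m}b_m)=0$; it is determined by $b_m|_\Gamma$. We require that the sum vanish on $\Gamma$ and that the outgoing beam be solenoidal. At leading order these conditions read
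\begin{equation}\label{lead}
a^-+a^++b_m\nabla\psi_m=0,\qquad\nabla\varphi_m\cdot a^+=0 .
\end{equation}
At higher orders the same system occurs with known right-hand sides. It is uniquely solvable because $\xi^+\cdot\zeta\ne0$. At the vertex itself, \eqref{lead} gives $a^+=-\Pi a^-$.

Let $\mathcal P$ be the space of $\mathbb C^3$-valued formal series on $\Gamma$ at $x_0$. One circuit defines a series $T(\beta)=\sum_j\beta^{-j}T_j$ of linear maps of $\mathcal P$. Its first term has the form $T_0a=(\iota Ra)\circ\varkappa^{-1}$. Here $\iota$ is a scalar series with $\iota(0)\ne0$, and $R$ is a matrix series whose value $R(0)$ is the product of the three projections $\Pi$. The map $\varkappa$ is the restriction of $\mathcal B^3$ to the Lagrangian. By \eqref{rho}, $R(0)$ has the eigenvalues $1,\varrho_*,0$, and the first has the eigenvector $e$. With suitable signs of the $\omega_j$, the eigenvalues of $d\varkappa(0)$ are $e^{i\omega_1}$ and $e^{i\omega_2}$.

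Thus $T_0$ is triangular with respect to the degree. Its diagonal block in degree $k$ has the eigenvalues
\[
\iota(0)e^{-il\cdot\omega},\qquad\iota(0)\varrho_*e^{-il\cdot\omega},\qquad0\qquad(l\in\mathbb N_0^2,\ |l|=k).
\]
By \eqref{NR}, the value $t_0=\iota(0)$ occurs exactly once, in degree zero. Hence $T_0a_0=t_0a_0$ for some $a_0\in\mathcal P$ with $a_0(0)=e$, and
\[
\mathcal P=\mathbb Ca_0\oplus(T_0-t_0)\mathcal P .
\]
We can therefore solve $T(\beta)a=t(\beta)a$ recursively, with $a=\sum\beta^{-j}a_j$ and $t(\beta)=\sum\beta^{-j}t_j$. The beam with amplitude $a$ is solenoidal, because the beam with amplitude $T(\beta)a$ is.

\step{Step 3 (Quasimodes).} Truncate the series in $\beta^{-1}$ at a high fixed order. Realize the Taylor series by smooth functions, and cut off near the links and vertices. By Rouch\'e's theorem, the truncated closing condition $e^{i\beta\ell}t(\beta)=1$ has complex solutions $\beta_j=2\pi j/\ell+O(1)$.

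Let $w$ be the sum of the three beams and the three layers for $\beta=\beta_j$, and put $h=1/|\beta_j|$. Then $\|w\|^2\asymp h$. If the order of truncation is high enough, a correction of size $O(h^{10})$ in $H^2(\Omega)$ gives $w\in D(\Lm)$ and $\|(\Lm-\beta_j^2)w\|=O(h^8)$. Since $\Lm$ is self-adjoint, $|\operatorname{Im}\beta_j^2|\,\|w\|=O(h^8)$. So we may replace $\beta_j^2$ by its real part.

On the triangle the leading amplitude is parallel to $e$. By \eqref{lead}, the leading term of $b_m$ therefore vanishes at $x_m$. By \eqref{psi}, the squared $L^2$ norm of each layer is at most a constant times
\[
\int_0^\infty\!\!\int_{\mathbb R^2}(|y|^2+s^2+h^2)\,e^{-(s+|y|^2)/(Ch)}\,dy\,ds\lesssim h^3 .
\]
The beams are solenoidal up to negligible errors. Hence $\|\Div w\|_{H^{-1}(\Omega)}^2\lesssim h^2\|w\|^2$, and Lemma \ref{quasi} applies with $\gamma=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
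(i) The angles of incidence of a triangle are half its interior angles, so their sum is $\pi/2$. One of them satisfies $\sin\vartheta\le1/2$. If $c\le2$, this reflection is not total. Theorem \ref{T2} then applies with $\gamma=1$, and Theorem \ref{T1} gives the matching lower bound.

(ii) Let $c>2$. An equilateral triangle inscribed in the equator of the unit sphere has $\vartheta=\pi/6$, so it is totally reflected. Perturb the sphere slightly, keeping the three vertices and their tangent planes. Arrange that at each vertex the principal curvatures are $k_1<1$ in the plane of the triangle and $k_2$ across it. Since $L_m=\sqrt3$, equation \eqref{jac} becomes
\[
y_{m+1}+y_{m-1}=\operatorname{diag}(2-4k_1,\ 2-3k_2)\,y_m .
\]
Thus $P$ has the eigenvalues $e^{\pm i\omega_1},e^{\pm i\omega_2}$, where
\[
\omega_1=\pi+3\arccos(1-2k_1),\qquad\omega_2=3\arccos(1-\tfrac32k_2).
\]
Choose $k_1,k_2$ close to $1$ so that these four numbers are distinct. The map $(k_1,k_2)\mapsto\omega$ is a local diffeomorphism there.

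Let $\mathcal O$ be a small neighborhood of this domain. Since $1$ is not an eigenvalue of $P$, the triangle persists throughout $\mathcal O$, and it remains totally reflected. The eigenvalues of $P$ stay on the unit circle, because they are simple and $P$ is symplectic. By \eqref{rho},
\[
0<\varpi_0+\varpi_1+\varpi_2<3\pi-\pi=2\pi,
\]
so $\varrho_*\ne1$.

For any domain in $\mathcal O$, we can vary the curvatures at the vertices while keeping the vertices and tangent planes fixed. This leaves $\varrho_*$ unchanged. By continuity, $\omega$ is still a submersive function of the curvatures. Hence each of the countably many inequalities in \eqref{NR} holds on an open dense subset of $\mathcal O$.

For a generic domain in $\mathcal O$, Proposition \ref{beam} therefore gives $\mathcal E(t)\gtrsim t^{-1}$, and Theorem \ref{T2} gives $\mathcal E(t)\lesssim t^{-1}$.
\end{proof}

\end{document}
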